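\documentclass[11pt,reqno]{amsproc}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title[Limits of manifolds with lower injectivity radius]{Topological Regularity Theorem for limits of manifolds with lower injectivity radius and bounded volume}
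\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Gromov-Hausdorff limit of closed Riemannian $n$-manifolds with $\inj\ge i_0>0$ and $\Vol\le V$. We prove that $X$ is a topological manifold if $n\ne 4$. No curvature bound is assumed. Such limits were known to be homology manifolds by Grove-Petersen-Wu, and to be manifolds under a lower Ricci bound by Anderson-Cheeger or an upper sectional bound by Lytchak-Nagano. As a consequence, the homeomorphisms in the finiteness theorem of Grove-Petersen-Wu for this class can be chosen equicontinuous in both directions. For $n=4$ we prove that $X\times\RR$ is a manifold.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the injectivity radius restricts the topology of a Riemannian manifold even when nothing is known about its curvature. For $n\ge 2$, consider the class
$$\cM(n,i_0,V):=\{(M^n,g)\text{ closed and connected}:~\inj(M)\ge i_0>0,~\Vol(M)\le V\}.$$
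Croke's volume estimate \cite{Croke} shows that it is precompact in the Gromov-Hausdorff topology. Yamaguchi \cite{Yam} proved that it contains finitely many homotopy types. Grove-Petersen-Wu \cite{GPW} improved this to finitely many homeomorphism types for $n\ge 4$, see also \cite{Ferry}. Their proof goes through the limit spaces, which they show to be homology manifolds. It leaves open whether the limit spaces are manifolds.

The answer is known under a one-sided curvature bound. If the Ricci curvature is bounded below, Anderson-Cheeger \cite{AnCh} proved that every limit is a manifold with a $C^\alpha$ Riemannian metric. If the sectional curvature is bounded above, the limit can have metric singularities, but Lytchak-Nagano \cite{LN} proved that it is still a topological manifold. Without a curvature bound, the strongest further result we know is the rectifiability of the limit, due to Sormani-Wenger \cite{SW}. There are also manifold theorems for Busemann $G$-spaces, see \cite{Thurston} and the recent work of Fujioka-Gu \cite{FG}. These do not apply here, since geodesics in a limit space can branch.

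In this paper we answer the question in every dimension except four.

\begin{theorem}\label{t:main}
Let $n\ne 4$, and let $M_i\in\cM(n,i_0,V)$ converge to $X$ in the Gromov-Hausdorff topology. Then $X$ is a closed topological $n$-manifold. Moreover, for large $i$ there are homeomorphisms $M_i\to X$ which change distances by at most $\epsilon_i$, where $\epsilon_i\to 0$.
\end{theorem}

\begin{remark}
The results of \cite{GPW,SW} hold whenever the volumes are bounded and small balls contract inside concentric balls of comparable radius. Theorem \ref{t:main} is false in that generality. For a standard example, take a compact contractible manifold $Q$ of dimension at least four whose boundary is not simply connected. In the suspension of $\partial Q$, replace the two vertices by smaller and smaller copies of $Q$. The limit is the suspension itself, which is not a manifold.
\end{remark}

Theorem \ref{t:main} gives a uniform version of the finiteness theorem.

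\begin{theorem}\label{t:finite}
Let $n\ne 4$. There are finitely many closed Riemannian manifolds $N_1,\dots,N_k$ and a function $\omega$ with $\lim_{t\to0}\omega(t)=0$, depending only on $n,i_0,V$, with the following property. Every $M\in\cM(n,i_0,V)$ admits a homeomorphism $h:N_j\to M$, for some $j$, such that both $h$ and $h^{-1}$ have modulus of continuity $\omega$.
\end{theorem}

In dimension four, we apply Theorem \ref{t:main} to the products of $M_i$ with a circle of length $2i_0$ and get the following.

\begin{corollary}\label{c:four}
If $X$ is a limit of manifolds in $\cM(4,i_0,V)$, then $X\times\RR$ is a topological manifold.
\end{corollary}

For $n\ge 5$, Edwards' theorem reduces Theorem \ref{t:main} to showing that two singular disks in $X$ can be made disjoint by a small perturbation. In \cite{LN} this is done with strainer maps, whose construction needs the curvature bound. Here the exponential maps have no known uniform continuity, and a pair of distance functions may degenerate in the limit. What survives is that two geodesic spheres of $M_i$, one centered on the other, meet in a standard $(n-2)$-sphere (Lemma \ref{l:disk}). We combine this with the rectifiability of $X$.

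The main step is to separate an arc from a disk inside a generic distance sphere $S\subset X$ (Proposition \ref{p:arcdisk}). We push the disk close to a union $Z$ of smaller spheres in $S$. We then choose the arc so that it crosses $Z$ transversally, and only at points where the tangent cones of $S$ are bi-Lipschitz to $\RR^{n-1}$. At those points Euclidean general position applies. Two disks in $X$ can then be separated in one ball at a time (Lemma \ref{l:ball}). Each such move can be as large as the ball, and no volume doubling is available to bound the overlap of the balls. Lemma \ref{l:cover} organizes the moves into few enough rounds that the total displacement stays small.

Several ingredients have earlier models. Slicing a sphere by a second distance function is used in \cite{Thurston,LN}. Daverman \cite{Dav81} showed that separating arcs from disks in a space $Y$ separates disks in $Y\times \RR$. Finding rectifiable curves in the fibers of a map to a sphere is an idea of Semmes \cite{Semmes}. Lemma \ref{l:cover} is a ball growing argument of the kind used in \cite{Gromov,LS}.

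We do not settle the four dimensional case.

\begin{question}
Is every limit of manifolds in $\cM(4,i_0,V)$ a topological manifold?
\end{question}

\section{Preliminary}

By scaling we assume $i_0=10$. We fix a sequence $M_i\to X$ in $\cM(n,10,V)$ and realize the convergence as Hausdorff convergence in a compact metric space. We write $d_p=d(p,\cdot)$, and denote by $B_r(p)$, $\bar B_r(p)$ and $S_r(p)$ the sets $\{d_p<r\}$, $\{d_p\le r\}$ and $\{d_p=r\}$ in $X$ or in $M_i$. All maps are continuous, and dimension means covering dimension.

\subsection{Volume estimate and rectifiability}

By \cite[Proposition 14]{Croke}, every ball of radius $t\le 5$ in $M_i$ has volume at least $c(n)t^n$. Let $\mu$ be a subsequential weak limit of the volume measures. It is a finite measure on $X$, and
\begin{align}\label{e:croke}
\mu(\bar B_t(x))\ge c(n)t^n\qquad\text{for all } x\in X,~0<t\le 1.
\end{align}
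Thus for $t\le 1$ a $t$-separated subset of $X$ has at most $C(n,V)t^{-n}$ points. In particular $\cH^n(X)<\infty$ and $\dim X\le n$.

\begin{theorem}[\cite{SW}]\label{t:SW}
Consider closed connected oriented Riemannian $n$-manifolds of uniformly bounded diameter and volume. Assume that, for fixed $\lambda$ and $t_0$, every ball of radius $t\le t_0$ contracts in the concentric ball of radius $\lambda t$. Then every Gromov-Hausdorff limit of such manifolds is countably $\cH^n$-rectifiable.
\end{theorem}

If the $M_i$ are not orientable, we apply this to their orientation covers. These lie in $\cM(n,10,2V)$, and a limit of them has a $1$-Lipschitz map onto $X$. So $X$ is rectifiable in all cases. By \cite{Kirchheim}, see also \cite[Lemma 4.1]{AK}, up to an $\cH^n$-null set $X$ is a countable union of bi-Lipschitz images of compact subsets of $\RR^n$.

We will also use Eilenberg's inequality \cite[2.10.25]{Federer}. If $F$ is a Lipschitz map from a metric space $A$ to $\RR^k$ or $\Sph^k$, and $m\ge k$, then
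\begin{align}\label{e:eilenberg}
\int^*\cH^{m-k}(F^{-1}(v))\,dv\le C(m)\,{\rm Lip}(F)^k\,\cH^m(A).
\end{align}

\subsection{Manifold recognition}

A metric space has the \emph{disjoint disks property} if any two maps of the disk $D^2$ into it can be uniformly approximated by maps with disjoint images.

\begin{theorem}\label{t:recognition}
The limit $X$ is an ANR homology $n$-manifold. If $n\ge 5$ and $X$ has the disjoint disks property, then $X$ is a topological $n$-manifold.
\end{theorem}

Indeed, by \cite{GPW} and its erratum, a finite dimensional limit of closed $n$-manifolds with a common contractibility function is an ANR homology $n$-manifold. For $n\ge5$ it is a cell-like image of a closed $n$-manifold, see also \cite{AT}. The second statement is then Edwards' theorem \cite{Edwards,Dav86}.

For $n=3$ we use the following combination of results of Ungar \cite{Ungar}, Raymond \cite{Raymond} and Dyer-Hamstrom \cite{DH}. They are collected in \cite[Section 4]{LN}.

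\begin{theorem}\label{t:bundle}
Let $F$ be an open map from a finite dimensional compact metric space onto a closed interval $I$. Assume that the fibers are uniformly locally $k$-connected for every $k$. Then $F$ is a Hurewicz fibration. If $F^{-1}({\rm int}\,I)$ is an ANR homology $3$-manifold, then over ${\rm int}\,I$ the map $F$ is a fiber bundle whose fibers are closed surfaces.
\end{theorem}

Finally we recall the $\alpha$-approximation theorem. A map $f:M\to N$ is a \emph{$\delta$-equivalence} if it has a homotopy inverse for which the tracks of both homotopies, measured in $N$, have diameter less than $\delta$.

\begin{theorem}[\cite{CF,Jak}]\label{t:alpha}
Let $N$ be a metric space which is a closed topological $n$-manifold, $n\ne4$. For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-equivalence from a closed $n$-manifold to $N$ is $\epsilon$-close to a homeomorphism.
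\end{theorem}

For $n=3$ this uses Perelman's solution of the Poincar\'e conjecture.

\subsection{Approximation of maps}

We often use the following classical fact \cite[Theorem VI.4]{HW}.

\begin{lemma}\label{l:HW}
If $P$ is a compact metric space with $\dim P\le k$, then every map from a closed subset of $P$ to $\Sph^k$ extends to $P$.
\end{lemma}

\begin{definition}
A metric space $Y$ is \emph{$(\lambda,t_0)$-connected} if, for all $k\ge0$ and $0<t\le t_0$, every map $\Sph^k\to Y$ with image of diameter at most $t$ extends to a map $D^{k+1}\to Y$ with image of diameter at most $\lambda t$.
\end{definition}

The next two lemmas are standard in the theory of retracts. We include the proofs because we need the linear estimate, and because $Y$ will not always be closed.

\begin{lemma}\label{l:approx}
Let $Y$ be a $(\lambda,t_0)$-connected subset of a metric space $W$. Let $P$ be a finite dimensional compact metric space, and let $P_0\subset P$ be closed, possibly empty. There is $C=C(\lambda,\dim P)$ such that the following holds for $0<\delta\le t_0/C$. Let $f:P\to W$ and $g_0:P_0\to\bar Y$ satisfy
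$$\dist(f,Y)<\delta\text{ on }P,\qquad d(f,g_0)<\delta\text{ on }P_0.$$
Then $g_0$ extends to $g:P\to\bar Y$ with $g(P\setminus P_0)\subset Y$ and $d(f,g)\le C\delta$.
\end{lemma}

\begin{proof}
Choose $\theta>0$ such that $f$ varies by less than $\delta$ on sets of diameter at most $2\theta$. Take a locally finite open cover of $P\setminus P_0$, of multiplicity at most $\dim P+1$, by nonempty sets $U$ with $\diam\, U<\min\{\theta,\dist(U,P_0)\}$. Pick $x_U\in U$. If $\dist(x_U,P_0)<\theta$, let $a_U\in P_0$ be a point nearest to $x_U$, and choose $y_U\in Y$ with
$$d(y_U,g_0(a_U))<\min\{\delta,\dist(x_U,P_0)\}.$$
Otherwise choose $y_U\in Y$ with $d(y_U,f(x_U))<\delta$. In both cases $d(y_U,f)<3\delta$ on $U$.

Extend $U\mapsto y_U$ over the nerve of the cover, one skeleton at a time. We can do this in $Y$ so that the diameter of the image of each simplex is at most a fixed multiple of the diameter of the image of its vertices. Composing with a partition of unity defines $g$ on $P\setminus P_0$, and $d(f,g)\le C\delta$. As $x\to a\in P_0$, the sets $U$ containing $x$ shrink to $a$, so the points $y_U$ tend to $g_0(a)$. Hence $g$ is continuous on $P$.
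\end{proof}

\begin{lemma}\label{l:limit}
Let $Y_i$ be compact $(\lambda,t_0)$-connected subsets of a compact metric space, with Hausdorff limit $Y$. Then $Y$ is $(2\lambda+2,t_0/2)$-connected.
\end{lemma}

\begin{proof}
Let $\gamma:\Sph^k\to Y$ have diameter at most $t\le t_0/2$. Pass to a rapidly converging subsequence. Lemma \ref{l:approx} gives maps $\gamma_i:\Sph^k\to Y_i$ converging uniformly to $\gamma$, and we may assume that $\gamma_1$ has an extension $\Gamma_1:D^{k+1}\to Y_1$ of diameter at most $2\lambda t$. Given $\Gamma_i$, Lemma \ref{l:approx} with $f=\Gamma_i$ and $g_0=\gamma_{i+1}$ gives an extension $\Gamma_{i+1}:D^{k+1}\to Y_{i+1}$ of $\gamma_{i+1}$. If the subsequence converges fast enough, then $\sum_i\sup d(\Gamma_i,\Gamma_{i+1})\le t$. The limit of the $\Gamma_i$ is the required extension of $\gamma$.
\end{proof}

\section{General position in distance spheres}

In this section we fix $p\in X$ and $p_i\in M_i$ with $p_i\to p$. For $0<r\le1$ we write
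$$S=S_r(p),\qquad S_i=S_r(p_i).$$
These sets carry the restricted metrics, and $S_i$ is diffeomorphic to $\Sph^{n-1}$. Our goal is Proposition \ref{p:arcdisk}.

\subsection{Local topology of distance spheres}

A point of $\bar B_3(p_i)$ can be moved inward or outward along a minimizing geodesic from $p_i$. Passing to the limit gives
\begin{align}\label{e:radial}
\dist(y,S_t(p))=|d_p(y)-t|\qquad\text{for } y\in\bar B_3(p),~0\le t\le3.
\end{align}
In particular, the closures of $B_r(p)$ and of $X\setminus\bar B_r(p)$ are both obtained by adding $S$.

\begin{lemma}\label{l:levels}
The spheres $S_i$ converge to $S$. The spaces $M_i$ and $S_i$ are $(4,r/4)$-connected. The spaces $X$, $S$, $B_r(p)$ and $X\setminus\bar B_r(p)$ are $(10,r/8)$-connected.
\end{lemma}

\begin{proof}
Let $I$ be one of $[0,\infty)$, $[0,a]$, $\{a\}$, $[a,\infty)$, where $r/2\le a\le 2r$, and let $Y_i=d_{p_i}^{-1}(I)$. Moving along geodesics from $p_i$ retracts $\{\dist(d_{p_i},I)\le r/4\}$ onto $Y_i$, and moves $y$ by $\dist(d_{p_i}(y),I)$. It follows that $Y_i\to d_p^{-1}(I)$.

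A map $\Sph^k\to Y_i$ of diameter at most $t\le r/4$ has image in a ball $\bar B_t(y)$ with $y\in Y_i$. Contract it in this ball and apply the retraction. The result lies in $Y_i\cap\bar B_{2t}(y)$. So $Y_i$ is $(4,r/4)$-connected, and $d_p^{-1}(I)$ is $(10,r/8)$-connected by Lemma \ref{l:limit}. Finally, each compact subset of one of the two open sets lies in some $d_p^{-1}(I)$ contained in that open set.
\end{proof}

\begin{lemma}\label{l:disk}
For $q\in S_i$ and $0<s<2r$, the set $S_i\cap\bar B_s(q)$ is diffeomorphic to $D^{n-1}$, with boundary $S_i\cap S_s(q)$.
\end{lemma}

\begin{proof}
The function $d_q^2$ is smooth on $S_i$ and has a nondegenerate minimum at $q$. Let $y\ne q$ be another critical point, and let $\gamma$ be the unit speed geodesic with $\gamma(0)=p_i$ and $\gamma(r)=y$. The minimizing geodesic from $y$ to $q$ is orthogonal to $S_i$ at $y$. Hence $q=\gamma(t)$ with $|t-r|=d(q,y)\le2r$. Since $|t|\le 3r<\inj(M_i)$, we get $|t|=d(p_i,q)=r$. Thus $t=-r$ and $d(q,y)=2r$. So $q$ is the only critical point in $S_i\cap\bar B_s(q)$, and Morse theory applies.
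\end{proof}

\subsection{Regular points and rectifiable arcs}

For the rest of this section we assume $n\ge5$.

\begin{definition}
A point $z\in S$ is \emph{regular} if every sequence $\rho_k\to0$ has a subsequence along which $(S,\rho_k^{-1}d,z)$ converges, in the pointed Gromov-Hausdorff sense, to a space bi-Lipschitz homeomorphic to $\RR^{n-1}$. The sphere $S$ is \emph{good} if $\cH^{n-1}(S)<\infty$ and $\cH^{n-1}$-almost every point of $S$ is regular.
\end{definition}

\begin{lemma}\label{l:good}
For every $p\in X$, the sphere $S_r(p)$ is good for almost every $r\in(0,1)$.
\end{lemma}

\begin{proof}
By \eqref{e:eilenberg} applied to $d_p$, it is enough to show that $\cH^n$-almost every $z$ with $0<d_p(z)<1$ is a regular point of $S_r(p)$, where $r=d_p(z)$.

Let $\varphi:K\to A\subset X$ be a bi-Lipschitz homeomorphism with $K\subset\RR^n$ compact. Extend $d_p\circ\varphi$ to a Lipschitz function on $\RR^n$. For $\cH^n$-almost every $z=\varphi(a)\in A$ the following hold:
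\begin{itemize}
\item[(1)] $a$ is a Lebesgue density point of $K$;
\item[(2)] the extension of $d_p\circ\varphi$ has a differential $\ell$ at $a$;
\item[(3)] $\mu(\bar B_\rho(z)\setminus A)=o(\rho^n)$ as $\rho\to 0$.
\end{itemize}
Here (3) is the density theorem \cite[2.10.19]{Federer} for the restriction of $\mu$ to $X\setminus A$. By (3) and \eqref{e:croke}, we have $\dist(y,A)=o(d(y,z))$ as $y\to z$ in $X$.

Let $\rho_k\to0$. By (1), the sets $\rho_k^{-1}(K-a)$ converge to $\RR^n$. Pull the metrics $\rho_k^{-1}d$ back to these sets by $\varphi$. They are uniformly bi-Lipschitz to the Euclidean metric, so a subsequence converges to a metric $d_\infty$ on $\RR^n$ with the same bounds. Therefore
$$(X,\rho_k^{-1}d,z)\to(\RR^n,d_\infty,0).$$
By (2), the functions $\rho_k^{-1}(d_p-r)$ converge to $\ell$. By \eqref{e:radial}, $\ell\ne0$ and the rescaled spheres converge to the whole hyperplane $\ker\ell$. So $z$ is regular. Countably many such sets $A$ cover almost all of $X$.
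\end{proof}

\begin{lemma}\label{l:arcs}
Let $S$ be good, and let $x,y\in S$ satisfy $0<d(x,y)<\delta\le r/2$. For every $\tau>0$ there is an embedded arc of finite length in $S\cap B_{3\delta}(x)$, with endpoints within $\tau$ of $x$ and $y$ respectively, such that $\cH^1$-almost all of its points are regular.
\end{lemma}

\begin{proof}
We may assume $\tau<d(x,y)/10$. By Lemmas \ref{l:approx} and \ref{l:levels}, for large $i$ there are maps $a:S\to S_i$ and $b:S_i\to S$, and a homotopy in $S_i$ from $a\circ b$ to the identity, all moving points by less than $\tau/100$. Fix such an $i$, and put $x'=a(x)$ and $y'=a(y)$.

By Lemma \ref{l:disk}, $\Delta=S_i\cap\bar B_{2\delta}(x')$ is a disk, with $x'$ and $y'$ in its interior. Collapse the complement of the interior of $\Delta$ to a point. The quotient is an $(n-1)$-sphere, and after removing $x'$ and $y'$ it is homotopy equivalent to $\Sph^{n-2}$. This gives a map
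$$F_0:S_i\setminus\{x',y'\}\to\Sph^{n-2}$$
which equals a constant $v_0$ outside $\Delta$ and has degree $\pm1$ on $S_i\cap S_{\tau/2}(x')$. Put
$$S'=S\setminus\big(B_{\tau/4}(x)\cup B_{\tau/4}(y)\big),\qquad K=S_i\setminus\big(B_{\tau/2}(x')\cup B_{\tau/2}(y')\big).$$
Then $K$ is a compact manifold with two boundary spheres, $b(K)\subset S'$, and $a(S')$ misses $x'$ and $y'$.

Choose a Lipschitz map $F:S'\to\Sph^{n-2}$ within $1/10$ of $F_0\circ a$. By \eqref{e:eilenberg} there is $v$ near $-v_0$ such that $\cH^1(F^{-1}(v))<\infty$ and $\cH^1$-almost all points of $F^{-1}(v)$ are regular. Note that $F^{-1}(v)\subset B_{3\delta}(x)$.

On $K$ the map $F\circ b$ is homotopic to $F_0$. Approximate it by smooth maps which, together with their restrictions to $\partial K$, have $v$ as a regular value. For each of them, the preimage of $v$ is a compact $1$-manifold with an odd number of points on the boundary sphere around $x'$. It therefore contains an arc joining the two boundary spheres. A Hausdorff limit of these arcs is a continuum in $(F\circ b)^{-1}(v)$ meeting both spheres. Its image under $b$ is a continuum in $F^{-1}(v)$ which meets $B_\tau(x)$ and $B_\tau(y)$. In a continuum of finite $\cH^1$-measure, any two points are joined by an embedded arc of finite length \cite[Theorem 4.4.7]{AmTi}. This gives the arc.
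\end{proof}

\subsection{Covering lemma}

\begin{lemma}\label{l:cover}
Let $A\subset X$ be compact and nonempty, and let $\epsilon>0$. There are finitely many points $q_j\in A$ and radii $r_j>0$, with the indices divided into $R$ classes, such that
\begin{itemize}
\item[(1)] the balls $B_{r_j}(q_j)$ cover $A$;
\item[(2)] $d(q_j,q_l)>2r_j+2r_l$ whenever $j\ne l$ are in the same class;
\item[(3)] $R\cdot\max_j r_j<\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t>0$ be small and let $Q$ be a maximal $t$-separated subset of $A$. Put $K=\lfloor\log_{10}t^{-1/2}\rfloor$ and $L=10^{4(n+1)}$. For small $t$ we have $\#Q\le t^{-n-1}\le L^K$.

We describe one round, which starts from a nonempty subset $Q'\subset Q$. For $q\in Q'$ let $N_k(q)=\#(Q'\cap\bar B_{10^kt}(q))$. Since $N_0(q)\ge1$ and $N_K(q)\le L^K$, there is $0\le k=k(q)<K$ such that
\begin{align}\label{e:doubling}
N_{k+1}(q)\le L\,N_k(q).
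\end{align}
Put $r(q)=2\cdot10^{k(q)}t$, so that $r(q)\le t^{1/2}$. Go through $Q'$ in order of decreasing $r(q)$, and select a point whenever it satisfies (2) with all points selected before it. The selected points $q_j$, with radii $r_j=r(q_j)$, form one class.

Every point of $Q'$ lies within $4r_j\le10^{k(q_j)+1}t$ of some $q_j$. By \eqref{e:doubling},
$$\#Q'\le L\sum_j\#\big(Q'\cap\bar B_{r_j/2}(q_j)\big).$$
The balls in this sum are disjoint. Remove their points from $Q'$. The open $t$-ball around each removed point lies in some $B_{r_j}(q_j)$.

Start from $Q'=Q$ and repeat. Each round removes at least a fraction $1/L$ of the remaining points, so none are left after $R\le1+L\ln\#Q$ rounds. This gives (1). Finally $R\max_j r_j\le C(n)t^{1/2}\ln(1/t)$, which is less than $\epsilon$ for small $t$.
\end{proof}

We now use such a cover to push two dimensional objects toward the boundaries of the balls.

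\begin{lemma}\label{l:push}
Take $q_j,r_j$ from Lemma \ref{l:cover} with $A=S$ and $\epsilon<r/2$. Let $s_j\in(r_j,2r_j)$ and
\begin{align}\label{e:Z}
Z=\bigcup_j Z_j,\qquad Z_j=S\cap S_{s_j}(q_j).
\end{align}
Let $P$ be a compact metric space with $\dim P\le2$. For every $\eta>0$, each map $f:P\to S$ is $5\epsilon$-close to a map $P\to S$ with image in the $\eta$-neighborhood of $Z$.
\end{lemma}

\begin{proof}
Choose $q_{j,i}\in S_i$ converging to $q_j$. By Lemma \ref{l:disk}, each $\Delta_j=S_i\cap\bar B_{s_j}(q_{j,i})$ is an $(n-1)$-disk. For large $i$ these disks cover $S_i$, and the disks in one class are disjoint. By Lemma \ref{l:approx}, there is a map $f_i:P\to S_i$ whose distance from $f$ tends to zero as $i\to\infty$.

We modify $f_i$ one class at a time. For each disk $\Delta_j$ in the class, replace the current map on the preimage of $\Delta_j$ by a map into $\partial\Delta_j$, keeping it fixed on the preimage of $\partial\Delta_j$. This is possible by Lemma \ref{l:HW}, because $\partial\Delta_j$ is a sphere of dimension $n-2\ge2$. Each class moves image points by at most $4\max_jr_j$, so the total movement is less than $4\epsilon$.

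Since the disks cover $S_i$, every point of $P$ takes part in at least one replacement. After the last such replacement its image lies on some $\partial\Delta_j$. As $i\to\infty$, the spheres $\partial\Delta_j$ accumulate only on $Z$. We finish by taking $i$ large and moving the map back to $S$ by Lemma \ref{l:approx}.
\end{proof}

\subsection{Separating arcs from disks}

\begin{proposition}\label{p:arcdisk}
Let $n\ge5$ and let $S$ be good. Let $G$ be a finite graph and $P$ a compact metric space with $\dim P\le2$. Any two maps $\alpha_0:G\to S$ and $f_0:P\to S$ can be uniformly approximated by maps into $S$ with disjoint images.
\end{proposition}

\begin{proof}
Fix $0<\epsilon<r/2$ and take $q_j,r_j$ from Lemma \ref{l:cover} with $A=S$. We choose the new map of $G$ first, then the radii $s_j$, then a scale $\rho$, and the new map of $P$ last.

\smallskip\noindent
\textbf{Step 1. Choice of the graph and the radii.}
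Put $\delta=\epsilon/4$. Subdivide $G$ so that the image of each edge has diameter less than $\delta$. Let $N$ be the number of vertices, and choose $0<\tau\le\delta/10$ with $20N\tau<\min_jr_j$.

Consider an edge $e$ whose endpoints map to $x$ and $y$. If $x=y$, map $e$ to this point. Otherwise take an arc $\beta_e$ from Lemma \ref{l:arcs}, parametrized by arclength. By Lemma \ref{l:levels}, join its endpoints to $x$ and $y$ by paths in $S$ of diameter at most $10\tau$. This defines a map $\alpha:G\to S$ with $d(\alpha,\alpha_0)\le\epsilon$ and
$$\alpha(G)=T\cup\bigcup_e{\rm im}\,\beta_e.$$
Here $T$ is compact and lies within $10\tau$ of the images of the vertices. So $d_{q_j}(T)$ has Lebesgue measure less than $r_j$.

Each function $u_{j,e}=d_{q_j}\circ\beta_e$ is Lipschitz. It therefore maps null sets, and the set where its derivative vanishes, to null sets. Hence we can choose $s_j\in(r_j,2r_j)\setminus d_{q_j}(T)$ with the following property. Whenever $u_{j,e}(t)=s_j$, the parameter $t$ is not an endpoint, the derivative $u'_{j,e}(t)$ exists and is nonzero, and $\beta_e(t)$ is regular. Such parameters are isolated, so there are finitely many. With $Z$ as in \eqref{e:Z}, the set
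$$\cC=\alpha(G)\cap Z$$
is thus a finite set of regular points, disjoint from $T$. If $\cC$ is empty, Lemma \ref{l:push} finishes the proof. Assume it is not.

Let $z=\beta_e(t_0)\in\cC$. If $z\in Z_j$, we have $\dist(\beta_e(t),Z_j)\ge|u_{j,e}(t)-s_j|$. The other sets $Z_j$ have positive distance from $z$. So there is $c\in(0,1)$ such that, for $t$ near $t_0$,
\begin{align}\label{e:transverse}
|t-t_0|\ge d(\beta_e(t),z)\ge\dist(\beta_e(t),Z)\ge c|t-t_0|.
\end{align}
By compactness, after decreasing $c$,
\begin{align}\label{e:cone}
\dist(y,Z)\ge c\,\dist(y,\cC)\qquad\text{for all }y\in\alpha(G).
\end{align}
Also, by \eqref{e:transverse}, for small $\rho$ the set $\alpha(G)\cap\bar B_\rho(z)$ is contained in the finitely many arcs
\begin{align}\label{e:shortarcs}
\beta_e\big([t_0-\rho/c,\,t_0+\rho/c]\big),\qquad\text{where }\beta_e(t_0)=z.
\end{align}

\smallskip\noindent
\textbf{Step 2. General position at the crossings.}
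We claim that there is $0<\rho<\epsilon$ with the following property. Every map $f:P\to S$ is $c\rho/3$-close to a map $g:P\to S$ whose image misses $\alpha(G)\cap\bar B_\rho(z)$ for all $z\in\cC$. It is important that $\rho$ does not depend on $f$.

Choose $\rho_k\to0$ such that, for every $z\in\cC$, the spaces $(S,\rho_k^{-1}d,z)$ converge to a space $Y_z$ bi-Lipschitz to $\RR^{n-1}$. Identify $Y_z$ with $\RR^{n-1}$ by such a homeomorphism, and realize the convergence inside a common proper metric space. After passing to a subsequence, the arcs \eqref{e:shortarcs} with $\rho=\rho_k$ converge to finitely many Lipschitz curves in $Y_z$. Let $\Lambda_z$ be their union.

Let $\kappa>0$ be a small number, fixed below. Take a cubical grid in $Y_z$ whose cubes have diameter less than $\kappa$, and let $\Sigma_z$ be its $2$-skeleton. The difference set $\Lambda_z-\Sigma_z$ has Hausdorff dimension at most $3<n-1$. After translating the grid, we therefore have
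\begin{align}\label{e:gap}
\dist(\Lambda_z,\Sigma_z)>0.
\end{align}

For the rest of this step we use the metric $\rho_k^{-1}d$, and $o(1)$ denotes a quantity which tends to zero as $k\to\infty$, independently of $f$. Given $f$, let $P_z\subset P$ be the preimage of the closed ball of radius $2$ around $z$. For large $k$ these compact sets are disjoint.

By Lemma \ref{l:approx}, $f|_{P_z}$ is $o(1)$-close to a map into $Y_z$. Push this map into $\Sigma_z$ by applying Lemma \ref{l:HW} to the cubes of dimension $n-1,n-2,\dots,3$ in turn. This moves points by less than $\kappa$. Apply Lemma \ref{l:approx} again to return to $S$. We get a map $g_z:P_z\to S$ such that
$$d(g_z,f)\le\kappa+o(1),\qquad \dist(g_z,\Sigma_z)=o(1).$$
By \eqref{e:gap}, for large $k$ the image of $g_z$ misses the arcs \eqref{e:shortarcs} at $z$.

By Lemmas \ref{l:approx} and \ref{l:levels}, for large $k$ the maps $g_z$ extend to one map $g:P\to S$ with $d(f,g)\le C\kappa$, where $C$ is a universal constant. Fix $\kappa$ with $C\kappa<c/3$. Points outside $P_z$ are then mapped by $g$ to distance more than $1$ from $z$. The claim follows with $\rho=\rho_k$ for a large $k$.

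\smallskip\noindent
\textbf{Step 3. Choice of the disk.}
Apply Lemma \ref{l:push} to $f_0$ with $\eta=c\rho/3$, and apply Step 2 to the result. We obtain $g:P\to S$ with $d(g,f_0)\le6\epsilon$ and $\dist(g,Z)\le2c\rho/3$. By \eqref{e:cone}, a common point of $g(P)$ and $\alpha(G)$ would lie within $\rho$ of $\cC$. Step 2 excludes this.
\end{proof}

\section{Topological regularity and uniform finiteness}

In this section we prove the disjoint disks property, first in a single ball and then in all of $X$. We then deduce the two theorems.

\subsection{Disjoint disks property}

\begin{lemma}\label{l:ball}
Let $n\ge5$, let $S=S_r(p)$ be good, and write $\bar B=\bar B_r(p)$. For all maps $f_1,f_2:D^2\to X$ and all $\eta>0$ there are maps $g_1,g_2:D^2\to X$ such that
\begin{itemize}
\item[(a)] $g_1(D^2)\cap g_2(D^2)\cap\bar B=\emptyset$;
\item[(b)] for each $k\in\{1,2\}$ and $x\in D^2$, either $d(f_k(x),g_k(x))<\eta$, or both $f_k(x)$ and $g_k(x)$ lie in $\bar B$.
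\end{itemize}
\end{lemma}

\begin{proof}
Write $B=B_r(p)$ and $E=X\setminus\bar B$. Let $\delta>0$ be small. Below, $C$ denotes universal constants.

We first move $f_1$ out of $B$. Put $P=f_1^{-1}(\bar B)$ and $P_0=f_1^{-1}(S)$. By Lemma \ref{l:approx}, for large $i$ we can approximate $f_1|_{P_0}$ by a map into $S_i$. Since $S_i$ is an $(n-1)$-sphere, this map extends over $P$ by Lemma \ref{l:HW}. Lemma \ref{l:approx} with $Y=S$ now extends $f_1|_{P_0}$ itself to a map $P\to S$. Together with $f_1$ on $D^2\setminus P$, this defines a map $f_1':D^2\to\bar E$ with $f'_1(P)\subset S$.

Next choose a piecewise linear function $u$ on $D^2$, nonzero at the vertices of its triangulation, such that
$$|u-(d_p\circ f_2-r)|<\delta.$$
Then $G=u^{-1}(0)$ is a finite graph. By \eqref{e:radial} and Lemma \ref{l:approx}, $f_2|_G$ is $C\delta$-close to a map into $S$. Proposition \ref{p:arcdisk} gives maps $\alpha:G\to S$ and $g:P\to S$ with disjoint images, which are $C\delta$-close to $f_2|_G$ and $f_1'|_P$.

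We now apply Lemma \ref{l:approx} to the open sets $B$ and $E$, as Lemma \ref{l:levels} and \eqref{e:radial} allow. Extend $g$ to a map $g_1$ on $D^2$ which is $C\delta$-close to $f_1'$ and sends $D^2\setminus P$ into $E$. Extend $\alpha$ separately over $\{u\le0\}$ and $\{u\ge0\}$. This gives a map $g_2$ which is $C\delta$-close to $f_2$, and sends $\{u<0\}$ into $B$ and $\{u>0\}$ into $E$. Then
$$g_1(D^2)\cap\bar B=g(P)\subset S,\qquad g_2(D^2)\cap S=\alpha(G),$$
which proves (a). For small $\delta$, the first alternative in (b) can fail only when $k=1$ and $x\in P$. In that case the second holds.
\end{proof}

\begin{proposition}\label{p:DDP}
If $n\ge5$, then $X$ has the disjoint disks property.
\end{proposition}

\begin{proof}
Let $f_1,f_2:D^2\to X$ and $0<\epsilon<1/2$. Apply Lemma \ref{l:cover} with $A=X$, and number the balls $1,\dots,J$, one class after another. By Lemma \ref{l:good}, choose $s_j\in(r_j,2r_j)$ such that $S_{s_j}(q_j)$ is good. The balls $\bar B_j=\bar B_{s_j}(q_j)$ cover $X$. Choose $0<\theta<\epsilon$ such that any two of them in the same class are more than $\theta$ apart.

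We apply Lemma \ref{l:ball} to $\bar B_1,\dots,\bar B_J$ in turn. We show by induction that after step $j$ the two images have no common point in $A_j=\bar B_1\cup\dots\cup\bar B_j$. Assume this holds after step $j-1$. By compactness, there is $0<\eta_j<\theta/J$ such that the $\eta_j$-neighborhoods of the two current images have no common point in $A_{j-1}$. Use $\eta=\eta_j$ in step $j$. By (a), the new images have no common point in $\bar B_j$. By (b), the part of each new image outside $\bar B_j$ lies in the $\eta_j$-neighborhood of the old image. So there is no common point in $A_{j-1}\setminus\bar B_j$ either. Since $A_J=X$, the final images are disjoint.

It remains to estimate how far the image of a point of either disk moves. Call its move in step $j$ small if it has length less than $\eta_j$. The small moves have total length less than $\theta$. By (b), any other move starts and ends in the ball $\bar B_j$. At most one such move occurs in each class, because small moves cannot carry the point from one ball of the class to another. Hence the total displacement is at most
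$$\theta+4R\max_jr_j<5\epsilon.$$
Since $\epsilon$ was arbitrary, this proves the proposition.
\end{proof}

\subsection{Proving Theorem \ref{t:main}}

For $n\ge5$, the space $X$ is a manifold by Proposition \ref{p:DDP} and Theorem \ref{t:recognition}. For $n=2$, every ANR homology manifold is a manifold.

Let $n=3$ and $x\in X$. By \eqref{e:radial} there is $p\in X$ with $d(p,x)=3/4$, and the map $d_p:d_p^{-1}([1/2,1])\to[1/2,1]$ is open and onto. Its fibers are $(10,1/16)$-connected by Lemma \ref{l:levels}. By Theorems \ref{t:recognition} and \ref{t:bundle}, a neighborhood of $x$ is a surface bundle over an open interval. So $X$ is a manifold in this case too.

Finally, Lemmas \ref{l:approx} and \ref{l:levels} give maps $M_i\to X$ and $X\to M_i$, together with homotopies from both compositions to the identity, which move points by distances tending to zero. By Theorem \ref{t:alpha}, for large $i$ there are homeomorphisms $M_i\to X$ which also move points by distances tending to zero. These are the required homeomorphisms. \qed

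\subsection{Proving Theorem \ref{t:finite}}

Let $\overline{\cM}$ be the Gromov-Hausdorff closure of $\cM(n,i_0,V)$. It is compact. Theorem \ref{t:main} implies the following statement.
\begin{itemize}
\item[($*$)] For $X\in\overline\cM$ and $\epsilon>0$, there is a compact neighborhood $K$ of $X$ in $\overline\cM$ such that every $Y\in K$ admits a homeomorphism $X\to Y$ changing distances by at most $\epsilon$.
\end{itemize}
For $Y\in\cM(n,i_0,V)$ this follows by contradiction. For general $Y$, pass through a member of $\cM(n,i_0,V)$ very close to $Y$.

We build a forest with finitely many nodes at each depth $k\ge1$. A node $a$ consists of a space $X_a\in\overline\cM$ and a homeomorphism $h_a:N\to X_a$ from a closed Riemannian manifold $N$. Let $d_a$ be the metric on $N$ pulled back by $h_a$. For a node of depth $k$, choose $\sigma_a>0$ such that
$$d_N(x,y)\ge1/k\quad\Longrightarrow\quad d_a(x,y)\ge\sigma_a.$$
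Choose $0<\epsilon_a\le\min\{\sigma_a/4,2^{-k}\}$. If $a$ has a parent $a'$, we also require $\epsilon_a\le\epsilon_{a'}/2$. Let $K_a$ be the neighborhood given by ($*$) for $X_a$ and $\epsilon_a$.

By Theorem \ref{t:main}, every $X\in\overline\cM$ is homeomorphic to a closed Riemannian manifold, so it defines a possible node of depth one. Keep finitely many of these whose neighborhoods cover $\overline\cM$. Their domains are the manifolds $N_j$. Given a node $a$, each $Y\in K_a$ defines a possible child, by composing $h_a$ with the homeomorphism from ($*$). Keep finitely many children whose neighborhoods cover $K_a$.

Now let $M\in\cM(n,i_0,V)$. There is an infinite branch $a_1,a_2,\dots$ with $M\in K_{a_k}$ for all $k$. All its nodes have the same domain $N=N_j$, and $|d_{a_{k+1}}-d_{a_k}|\le\epsilon_{a_k}$. So the metrics $d_{a_k}$ converge uniformly to a pseudometric $d_\infty$, with $|d_\infty-d_{a_k}|\le2\epsilon_{a_k}$. For every $k$ we get
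\begin{align}\label{e:moduli}
d_\infty\le d_{a_k}+2^{1-k},\qquad\text{and}\qquad d_\infty(x,y)\ge\sigma_{a_k}/2\ \text{ if }\ d_N(x,y)\ge1/k.
\end{align}
Thus $d_\infty$ is a metric which induces the topology of $N$. Both $(N,d_\infty)$ and $M$ are Gromov-Hausdorff limits of $X_{a_k}$, so they are isometric. Since there are only finitely many nodes at each depth, \eqref{e:moduli} gives a modulus of continuity for the identity $(N,d_N)\to(N,d_\infty)$ and for its inverse which does not depend on $M$. \qed

\end{document}
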